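# W\*-superrigidity for free Araki–Woods factors and free Bogoljubov flows with singular continuous spectrum

Claude

*Autonomous unpublished manuscript*

**Abstract.** For a large class of weakly mixing orthogonal representations $V$ of $\mathbb R$, we prove that the free Araki–Woods factor of $V$ remembers $V$, including its multiplicity function. Every isomorphism onto any other free Araki–Woods factor is a second quantization composed with an inner automorphism. The same holds for cocycle conjugacies of the free Bogoljubov flow of $V$ on $L(\mathbb F_\infty)$. The class contains all weakly mixing representations with porous spectrum, a continuum of mixing representations, and the representations with generic spectral measure.

## 1. Introduction

A *representation* is a strongly continuous orthogonal representation $U$ of $\mathbb R$ on a nonzero separable real Hilbert space. It is determined by its multiplicity function and the class of its symmetric spectral measure $\mu_U$. It is weakly mixing if $\mu_U$ has no atoms. It is mixing if $\mu_U$ is Rajchman, meaning that $\widehat{\mu_U}$ vanishes at infinity.

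Two objects are attached to $U$:

- Voiculescu's tracial algebra $\Gamma_0(U)\cong L(\mathbb F_{\dim U})$ with its free Bogoljubov flow $\alpha^U$ [VDN];
- Shlyakhtenko's free Araki–Woods factor $\Gamma_1(U)$ with its free quasi-free state [Sh97].

The basic problem is to decide how much of $U$ is remembered by the factor $\Gamma_1(U)$, or by the cocycle conjugacy class of the flow.

### Earlier work

Shlyakhtenko [Sh97] classified the type III factors $\Gamma_1(U)$ for almost periodic $U$. The complete invariant is the group generated by the eigenvalues.

Houdayer, Shlyakhtenko and Vaes [HSV] treated the case where $\mu_U$ has an atom different from $0$. They showed that isomorphic factors are then isomorphic in a state-preserving way, so that the class of $\bigvee_k\mu_U^{*k}$ is an invariant. They obtained a complete classification when, in addition, the continuous part satisfies $\mu_c*\mu_c\ll\mu_c$. Isono [Is] has carried this strategy over to $q$-Araki–Woods factors.

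Keneda and Shlyakhtenko [KS] classified up to cocycle conjugacy the flows of $(\mathbf 1\oplus\pi)^{\oplus\infty}$, where $\pi$ is mixing and $\pi\otimes\pi\cong\pi$.

These arguments need a nonamenable fixed-point algebra, and for weakly mixing $U$ that algebra is $\mathbb C$. In the weakly mixing case, many factors have been distinguished by Connes' $\tau$-invariant or by properties of the continuous core [Sh04, Ho, Ha, STV]. However, $\tau$ does not see multiplicity, and it is the same for all mixing representations. To our knowledge, no classification theorem was available in this case.

### Results

For a probability measure $\nu$ on $\mathbb R$, $u\in\mathbb R$ and $h>0$, put
$$\omega_\nu(u,h)=\sup_\chi\Big|\int\big(\chi(z+u)-\chi(z)\big)\,d\nu(z)\Big|,$$
where $\chi$ ranges over the $h^{-1}$-Lipschitz functions $\mathbb R\to[0,1]$. Call $\nu$ **rough** if it has compact support and
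$$\limsup_{h\to0}\ \inf_{|u|\ge h}\ \omega_\nu(u,h)>0 .$$
Thus, at some arbitrarily fine resolutions, $\nu$ has no approximate period. Call a finite measure $\mu$ **translation-singular** if $\delta_u*\mu\perp\mu$ for all but countably many $u$.

We consider two conditions on a representation $V$.

- **(R)** Some rough measure is absolutely continuous with respect to $\mu_V$.
- **(S)** Either $\mu_V$ is translation-singular, or it is Rajchman and singular to Lebesgue measure.

An orthogonal equivalence $O$ from $V$ to $U$ induces isomorphisms $\Gamma(O):\Gamma_\kappa(V)\to\Gamma_\kappa(U)$ for $\kappa=0,1$.

**Theorem A.** *Let $V$ be weakly mixing and satisfy (R) and (S). Let $U$ be any representation. Then the following are equivalent:*

1. *$\Gamma_1(U)\cong\Gamma_1(V)$;*
2. *the free Bogoljubov flows of $U$ and $V$ are cocycle conjugate;*
3. *$U$ and $V$ are orthogonally equivalent.*

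*More precisely, every isomorphism in (1) and every cocycle conjugacy in (2) has the form $\operatorname{Ad}x\circ\Gamma(O)$ with $x$ unitary. The group $\operatorname{Out}(\Gamma_1(V))$ is isomorphic to the group of orthogonal operators commuting with $V$.*

A set $E\subset\mathbb R$ is *porous* if, for some $a>0$, every bounded interval $I$ contains an interval of length $a|I|$ disjoint from $E$. By Proposition 3.3, Theorem A applies, with any multiplicity function, in the following cases:

- **(a)** $\mu_V$ is atomless and carried by a countable union of porous sets.
- **(b)** $\mu_V$ is the symmetrization of an atomless non-Lebesgue probability measure on $[0,1)$ that is invariant and mixing for $z\mapsto bz \bmod 1$, where $b\ge2$ is an integer. Biased coin-tossing measures are examples.
- **(c)** $\mu_V$ is the symmetrization of a Baire generic probability measure on $[0,1]$.

For instance, for $0<\lambda<\frac12$, let $V_\lambda$ have multiplicity one and spectral measure the law of $\sum_n\pm\lambda^n$. These Cantor measures have porous supports and distinct dimensions. Hence the free powers
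$$\Gamma_1(V_\lambda)^{*k}=\Gamma_1(V_\lambda^{\oplus k}),\qquad 0<\lambda<\tfrac12,\quad k=1,2,\dots,\infty,$$
are pairwise non-isomorphic. By Salem's theorem [Sa], $V_\lambda$ is mixing unless $1/\lambda$ is a Pisot number. The dependence on $k$ contrasts with the almost periodic case and with the recent isomorphism of the free group factors [OAI].

Theorem A combines two independent results.

**Theorem B.** *Let $V$ be weakly mixing and satisfy (R), and let $U$ be arbitrary. After composition with an inner automorphism, every isomorphism $\Gamma_1(V)\to\Gamma_1(U)$ preserves the free quasi-free states. Likewise, every cocycle conjugacy between the free Bogoljubov flows becomes a conjugacy.*

**Theorem C.** *Let $V$ be weakly mixing. Let $\Theta$ be a state-preserving isomorphism $\Gamma_1(V)\to\Gamma_1(U)$, or a conjugacy of the free Bogoljubov flows.*

1. *If $V$ satisfies (S), then $\Theta=\Gamma(O)$ for an orthogonal equivalence $O$.*
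2. *If $V$ is any mixing representation, then the singular parts of $U$ and $V$ are equivalent.*

The proof of Theorem C also gives a new classification in the setting of [HSV]. Write $\mu_{U,c}$ for the continuous part of $\mu_U$ and $\Lambda_U$ for the group generated by its atoms. Let $\delta_\Lambda$ be a finite atomic measure whose set of atoms is $\Lambda$.

**Corollary D.** *Suppose that $\Lambda_V\neq\{0\}$ and that $\mu_{V,c}$ is translation-singular. Then $\Gamma_1(U)\cong\Gamma_1(V)$ if and only if $\Lambda_U=\Lambda_V$ and $\mu_{U,c}*\delta_{\Lambda_V}\sim\mu_{V,c}*\delta_{\Lambda_V}$.*

We do not classify all free Araki–Woods factors. In particular, (R) fails for absolutely continuous spectrum, and we do not know whether Theorem A holds for every singular Rajchman measure.

### Method

To prove Theorem B we use Popa's malleable deformation [Po, HR] to compare a flow with a small rotation of itself. Their discrepancy is described by a measure $m$ on $\mathbb R$. If $m$ had no atom, we could adjust the angle so that $m$ just begins to spread at a prescribed resolution. A left–right symmetry of the Fock space then produces approximate periods of $\nu$ at that resolution, contradicting (R).

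Theorem C is a free relative of the Foiaş–Strătilă theorem on Gaussian systems [FS], with a different proof.

## 2. Notation

Let $H$ and $K$ be the complexified spaces of $U$ and $V$. Inner products are linear in the first variable. Write $U_t=e^{itD}$, and $g\xi=g(D)\xi$ for bounded Borel $g$. Let $H_b$ be the space of vectors with bounded spectral support. We use the same notation for $V$.

Fix $\kappa\in\{0,1\}$, and define antilinear involutions of $H_b$ by
$$S\xi=\overline{e^{\kappa D/2}\xi},\qquad F\xi=\overline{e^{-\kappa D/2}\xi}.$$
They commute with $U_t$, reflect spectral supports, and satisfy $\langle S\xi,F\eta\rangle=\langle\eta,\xi\rangle$.

Let $\ell,r$ be the left and right creation operators on the full Fock space $\mathcal F(H)$, with vacuum $\Omega_U$. Put
$$s(\xi)=\ell(\xi)+\ell(S\xi)^*,\qquad d(\xi)=r(\xi)+r(F\xi)^*,\qquad \Gamma_\kappa(U)=\{s(\xi):\xi\in H_b\}''.$$
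The following facts are standard [VDN, Sh97].

- The vacuum is cyclic and separating. The operators $d(\xi)$ lie in the commutant. We have $s(\xi)^*=s(S\xi)$ and $d(\xi)^*=d(F\xi)$.
- The flow $\alpha^U_t=\operatorname{Ad}\mathcal F(U_t)$ sends $s(\xi)$ to $s(U_t\xi)$. For $\kappa=0$ the vacuum state $\varphi_U$ is a trace. For $\kappa=1$ its modular group is $\alpha^U$.
- We have $\Gamma(O)(s(\eta))=s(O\eta)$. A subrepresentation gives a subalgebra with a state-preserving conditional expectation, implemented by the projection onto its Fock space.

The tensor product of a weakly mixing unitary representation with any other has no eigenvectors. So if $V$ is weakly mixing, then $\alpha^V$ is ergodic and $\varphi_V$ is its only invariant normal state.

An isomorphism $\Theta:\Gamma_\kappa(V)\to\Gamma_\kappa(U)$ is a *cocycle conjugacy* if
$$\Theta\alpha^V_t\Theta^{-1}=\operatorname{Ad}v_t\circ\alpha^U_t$$
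for a strongly continuous family of unitaries with $v_{t+t'}=v_t\alpha^U_t(v_{t'})$. It is a *conjugacy* if one can take $v_t=1$. For $\kappa=1$, every isomorphism is a cocycle conjugacy by Connes' cocycle theorem [Co], and every state-preserving isomorphism is a conjugacy. We can therefore treat $\kappa=0$ and $\kappa=1$ together.

We use standard forms [Haa], with right action $az=Jz^*Ja$. Every automorphism has a canonical unitary implementation. This unitary commutes with $J$ and fixes the positive-cone vector of each invariant normal state. The implementation of $\operatorname{Ad}v$ is $vJvJ$, and that of $\Gamma(O)$ is $\mathcal F(O)$.

## 3. Translates of measures

The function $\omega_\nu(u,h)$ is even and subadditive in $u$, nonincreasing in $h$, and at most $\frac12\|\delta_u*\nu-\nu\|$. For finite measures put
$$Z(\nu,\sigma)=\{u:\delta_u*\nu\not\perp\sigma\},\qquad G(\nu,\varepsilon)=\{u:\|\delta_u*\nu-\nu\|\le\varepsilon\}.$$
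The sets $G(\nu,\varepsilon)$ are closed.

**Lemma 3.1.** *For every $\varepsilon>0$, the set $Z(\nu,\sigma)$ is covered by countably many translates of sets $G(\nu_0,\varepsilon)$, where the $\nu_0\ll\nu$ are compactly supported probability measures.*

*Proof.* For each $u\in Z(\nu,\sigma)$ choose such a measure $\nu_u$ with $\delta_u*\nu_u\ll\sigma$. The pairs $(\nu_u,\delta_u*\nu_u)$ lie in the separable space $L^1(\nu)\times L^1(\sigma)$, so countably many of them are dense among all. If the pairs of $u$ and $u_0$ are $\varepsilon/2$-close in both coordinates, then $u-u_0\in G(\nu_{u_0},\varepsilon)$. ∎

Part (2) of the next lemma is in the spirit of the results of Host, Méla and Parreau on quasi-invariance groups [HMP].

**Lemma 3.2.**

1. *If $\nu$ is translation-singular, then $Z(\nu,\sigma)$ is countable for every $\sigma$. Consequently, translation-singularity is preserved by translations, reflection, countable sums and passage to absolutely continuous measures.*
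2. *If $\nu$ is singular to Lebesgue measure, then $Z(\nu,\sigma)$ is null for every Rajchman measure.*

*Proof.* (1) Apply Lemma 3.1, noting that $G(\nu_0,1)\subset Z(\nu,\nu)$.

(2) Translates and restrictions of Rajchman measures are Rajchman. So it suffices to show that no set $G(\nu_0,1)$ from Lemma 3.1 carries a Rajchman probability measure $\rho$.

The functions $f_a(z)=\big(\nu_0([z-a,z+a])/2a\big)^{1/2}$, for $0<a<1$, are unit vectors of $L^2(\mathbb R)$ supported in a fixed compact set. They tend to $0$ almost everywhere as $a\to0$. Hence $\|f_a\|_1\to0$, and $\hat f_a\to0$ uniformly. For $u\in G(\nu_0,1)$,
$$\int f_a(z)f_a(z-u)\,dz\ \ge\int\min\big(f_a(z)^2,f_a(z-u)^2\big)\,dz\ \ge\ \tfrac12 .$$
Integrate against $\rho$ and use Plancherel's theorem, with $\|\hat f_a\|_2=1$. This gives $\frac12\le\int|\hat\rho|\,|\hat f_a|^2$. The right side tends to $0$, a contradiction. ∎

**Proposition 3.3.** *In cases (a), (b) and (c), $V$ is weakly mixing and satisfies (R), and $\mu_V$ is translation-singular.*

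*Proof.* Consider a compactly supported probability measure $\nu$ for which there is $c>0$ such that
$$\liminf_{u\to0}\omega_{\nu_0}(u,|u|)\ge c\quad\text{for every probability measure }\nu_0\ll\nu. \tag{3.1}$$
Each set $G(\nu_0,c/2)$ is then discrete, because differences of its points lie in $G(\nu_0,c)$. By Lemma 3.1, $\nu$ is translation-singular.

Such a $\nu$ is also rough. For some $u_0>0$ we have $\omega_\nu(u,h)\ge c/2$ whenever $h\le|u|\le u_0$. Choose $N$ with $Nu_0\ge u_0+\operatorname{diam}\operatorname{supp}\nu$. If $|u|\ge u_0\ge h$, then $\omega_\nu(Nu,h)=1$, so $\omega_\nu(u,h)\ge1/N$.

(a) Let $\nu_0$ be a probability measure on a porous set $E$ with constant $a$, and let $N\ge3/a$ be an integer. Put $\chi=\min(1,\operatorname{dist}(\cdot,E)/|u|)$. For every $z$, the interval between $z$ and $z+Nu$ contains a gap of length $3|u|$. Hence $\sum_{j=1}^N\chi(z+ju)\ge1$. Integrating gives $1\le N^2\omega_{\nu_0}(u,|u|)$. So (3.1) holds for every probability measure on a bounded porous set. Conclude by Lemma 3.2(1).

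(b) Choose an integer $l\ge1$ with $c_l=\int e^{2\pi ilz}d\nu\neq0$. For a probability measure $\nu_0\ll\nu$, mixing gives $\int e^{2\pi ilb^jz}d\nu_0\to c_l$. For small $u$, choose $j$ with $lb^j|u|\in[\frac1{2b},\frac12]$. The character $e^{2\pi ilb^jz}$ is $\pi/|u|$-Lipschitz, and translation by $u$ multiplies it by a scalar bounded away from $1$. Testing with its rescaled real and imaginary parts proves (3.1).

(c) Let $\mathcal O_k$ be the set of $\nu$ such that $\inf_{|u|\ge h}\omega_\nu(u,h)>1-1/k$ for some $h<1/k$. This set is weakly open. It contains the uniform measure on any set $E$ of more than $k$ points whose nonzero differences are all distinct: test with $\min(1,\operatorname{dist}(\cdot,E)/h)$ for small $h$. So it is dense. Every $\nu\in\bigcap_k\mathcal O_k$ is rough and singular to all its nontrivial translates. Atomless measures are also generic. ∎

## 4. Local rigidity

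In Sections 4 and 5, $V$ is weakly mixing and satisfies (R). Let $\Theta:\Gamma_\kappa(V)\to M=\Gamma_\kappa(U)$ be a cocycle conjugacy with cocycle $v$. Write $y(\eta)=\Theta(s(\eta))$ and $\psi=\varphi_V\circ\Theta^{-1}$.

### 4.1. The deformation

Let $N=\Gamma_\kappa(U\oplus U)$, in standard form on $\mathcal H=\mathcal F(H\oplus H)$. Its flow $\alpha$ is implemented by $\mathcal U_t=\mathcal F(U_t\oplus U_t)$. Embed $M$ in $N$ using the first summand. As an $M$-bimodule,
$$\mathcal H=L^2(M)\ \oplus\ \big(L^2(M)\otimes\mathcal K\otimes L^2(M)\big), \tag{4.1}$$
where $\mathcal K$ is spanned by the words that begin and end in the second summand.

Let $\Omega\in L^2(M)$ be the positive-cone vector of $\psi$. It is also that of $\psi\circ E_M$, so it is cyclic and separating for $N$. The flow $\beta_t=\operatorname{Ad}v_t\circ\alpha_t$ of $N$ preserves this state. Its canonical implementation $B_t=v_tJv_tJ\,\mathcal U_t$ therefore fixes $\Omega$.

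By uniqueness of the standard form, we may identify $L^2(M)$ with $\mathcal F(K)$ so that $\Omega$ is the vacuum. For $\eta\in K_b$, let $\ell(\eta)$ act on the leftmost copy of $L^2(M)$ in each summand of (4.1), and let $r(\eta)$ act on the rightmost copy. Then
$$y(\eta)=\ell(\eta)+\ell(S\eta)^*\in N,\qquad d(\eta):=r(\eta)+r(F\eta)^*\in N',\qquad d(\eta)\Omega=y(\eta)\Omega .$$
If $P_\Omega$ is the projection onto $\mathbb C\Omega$, then
$$[\ell(\eta')^*,d(\eta)]=[r(\eta')^*,y(\eta)]=\langle\eta,\eta'\rangle P_\Omega. \tag{4.2}$$

Let $T_\tau$ be the second quantization of the rotation of $H\oplus H$ by the angle $\tau$. The automorphisms $\theta_\tau=\operatorname{Ad}T_\tau$ of $N$ commute with $\alpha$. For a given $\tau$, put
$$w_t=\theta_\tau(v_t)v_t^*,\qquad W_t=w_tB_t=e^{itA}.$$
Here $w$ is a $\beta$-cocycle, so $W$ is a unitary representation. Let $m^\tau$ be the spectral measure of $\Omega$ for $A$.

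A prime will denote transport by $T_\tau$. Thus $y'(\eta)=T_\tau y(\eta)T_\tau^*$, and similarly for $d'$ and $\ell'$. Also $\Omega'=T_\tau\Omega$ and $\beta'_t=\theta_\tau\beta_t\theta_\tau^{-1}=\operatorname{Ad}w_t\circ\beta_t$. We have
$$W_ty'(\eta)W_t^*=y'(V_t\eta),\qquad W_td(\eta)W_t^*=d(V_t\eta),\qquad W_t\Omega'=\Omega'w_t. \tag{4.3}$$
The last identity holds because the canonical implementation of $\beta_t'$, which is $a\mapsto(W_ta)w_t^*$, fixes $\Omega'$.

**Proposition 4.1.** *For all sufficiently small $\tau>0$, the measure $m^\tau$ has an atom.*

The rest of this section proves the proposition. Suppose that it is false.

### 4.2. Choice of angles and scales

Take a rough measure $\nu\ll\mu_V$ and a unit vector $e\in K_b$ with spectral measure $\nu$. There are $c>0$ and arbitrarily small $h$ such that $\omega_\nu(u,h)\ge2c$ for $|u|\ge h$. By subadditivity, such $h$ satisfy
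$$\omega_\nu(u,h)\ge c\min(1,|u|/h)\qquad(u\in\mathbb R). \tag{4.4}$$
Below, $C$ denotes constants depending only on a bound for the support of $\nu$. Fix $\varepsilon\in(0,\frac12)$, to be chosen at the end in terms of $c$ and $C$.

Let $\Lambda(u)=\max(0,1-|u|)$, and put
$$\Phi(\tau,h)=\max_{z\in\mathbb R}\int\Lambda\big((u-z)/h\big)\,dm^\tau(u).$$
The Fourier transform of $m^\tau$ is $\langle\theta_\tau(v_t)v_t^*\Omega,\Omega\rangle$, so $m^\tau$ depends weakly continuously on $\tau$. Hence $\Phi(\cdot,h)$ is continuous, and $\Phi(0,h)=1$. If $m^\tau$ is atomless, then $\Phi(\tau,h)\to0$ as $h\to0$.

The intermediate value theorem therefore gives $\tau_k\to0$, and $h_k\to0$ satisfying (4.4), such that
$$\Phi(\tau_k,h_k)=1-\varepsilon .$$
Multiplying $w_t$ by a character of $t$ translates $m^{\tau_k}$ and preserves (4.3). So we may assume that the maximum is attained at $z=0$.

From now on we suppress the index $k$, and limits are taken as $k\to\infty$. After passing to a subsequence, the images of $m=m^{\tau_k}$ under $u\mapsto u/h$ converge vaguely to a measure $\bar m$. It satisfies
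$$\int\Lambda\,d\bar m=1-\varepsilon\ \ge\int\Lambda(u-z)\,d\bar m(u)\qquad(z\in\mathbb R). \tag{4.5}$$
Since $\|\Omega'-\Omega\|\to0$, (4.3) gives
$$\sup_t\|w_t\Omega-\Omega w_t\|\to0. \tag{4.6}$$

### 4.3. Asymptotic relations

The measure $\nu$ is atomless. So for each $n$ we can partition a fixed symmetric interval containing its support into symmetric Borel sets $E_1,\dots,E_n$ of measure $1/n$. Put $K_i=1_{E_i}K$ and $e_i=1_{E_i}e$. The spaces $K_i$ are invariant under $V_t$, $S$ and $F$. On them, the maps $S,F,y,d$ have norm at most $C$.

For families of vectors indexed by $i\le n$, write $a_i\approx b_i$ if $\sum_i\|a_i-b_i\|^2\to0$. Let $n=n_k\to\infty$ so slowly that
$$y'(e_i)\Omega\approx y(e_i)\Omega,\qquad y'(Se_i)\Omega\approx y(Se_i)\Omega. \tag{4.7}$$

Define $\ell_i,r_i:K_i\otimes\mathcal H\to\mathcal H$ by $\ell_i(\eta\otimes a)=\ell(\eta)a$ and $r_i(\eta\otimes a)=r(\eta)a$. The $\ell_i$ are isometries with orthogonal ranges, and so are the $r_i$.

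Relations (4.8)–(4.10) below hold uniformly over $\eta_i,\zeta_i\in K_i$ of norm at most $Cn^{-1/2}$, and over bounded sets of $a,b\in\mathcal H$ and $x,z\in N$. They also hold with primes. First,
$$\begin{aligned}
y(\eta_i)a&\approx\ell_i(\eta_i\otimes a),&\qquad \ell_i^*d(\eta_i)a&\approx\langle a,\Omega\rangle\,\eta_i\otimes\Omega,\\
d(\eta_i)a&\approx r_i(\eta_i\otimes a),& r_i^*y(\eta_i)a&\approx\langle a,\Omega\rangle\,\eta_i\otimes\Omega .
\end{aligned}\tag{4.8}$$
Indeed, by (4.2) the errors in the first line are $\ell(S\eta_i)^*a$ and $(1\otimes d(\eta_i))\ell_i^*a$. Both have norm at most $Cn^{-1/2}\|\ell_i^*a\|$, and $\sum_i\|\ell_i^*a\|^2\le\|a\|^2$. The second line is the same with $r_i$.

The first line of (4.8) gives
$$\sum_i\langle y(\zeta_i)a,d(\eta_i)b\rangle=\langle a,\Omega\rangle\langle\Omega,b\rangle\sum_i\langle\zeta_i,\eta_i\rangle+o(1). \tag{4.9}$$
Taking $a=\Omega zz^*$ and $b=x^*x\Omega$, we get
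$$\sum_i\|x\,y(\eta_i)\Omega z\|^2=\|x\Omega\|^2\|\Omega z\|^2\sum_i\|\eta_i\|^2+o(1). \tag{4.10}$$

Finally, uniformly in $t$,
$$y'(e_i)W_t\Omega\approx y(e_i)W_t\Omega,\qquad d'(e_i)W_t\Omega\approx d(e_i)W_t\Omega. \tag{4.11}$$
The first relation follows from (4.6) and (4.7), since $W_t\Omega=w_t\Omega$. For the second, use
$$d(e_i)w_t\Omega=w_ty(e_i)\Omega\approx w_ty'(e_i)\Omega'=d'(e_i)w_t\Omega'.$$

### 4.4. A transport inequality

Fix $\delta\in(0,1)$, and divide $\mathbb R$ into the cells $I_j=[(j-\frac12)\delta h,(j+\frac12)\delta h)$, $j\in\mathbb Z$. Put
$$e_{ij}=1_{I_j}e_i,\qquad\Omega_p=1_{I_p}(A)\Omega,\qquad m_p=\|\Omega_p\|^2,$$
$$\Sigma_q=\{(j,p,l)\in\mathbb Z^3:|j+p-l-q|\le3\}.$$

We first record an estimate. For any vectors $X_p\in K\otimes\mathcal H$ and $b\in\mathcal H$, and any Borel functions $g_p:\mathbb R\to[0,1]$,
$$\sum_{(j,p,l)\in\Sigma_q}\big|\langle X_p,\ Sg_pe_{ij}\otimes d(e_{il})b\rangle\big|\le\frac Cn\|b\|\Big(\sum_p\|X_p\|^2\Big)^{1/2}. \tag{4.12}$$
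To see this, fix one of the seven values of $j+p-l-q$. For fixed $p$, the tensors are mutually orthogonal as $j$ varies, and their norms are at most $C\|e_{ij}\|\|e_{il}\|\|b\|$. So the sum over $j$ is at most
$$C\|b\|\,\|X_p\|\Big(\sum_j\|e_{ij}\|^2\|e_{il}\|^2\Big)^{1/2}.$$
Now apply Cauchy–Schwarz in $p$, and use $\|e_i\|^2=1/n$. The same proof gives (4.12) for the tensors $g_pe_{il}\otimes y'(Se_{ij})b$.

Let $P\subset\mathbb Z$ be finite, and let $b\in\mathcal H$ have $A$-spectral support in $I_{q-1}\cup I_q\cup I_{q+1}$. For a family $g=(g_p)_{p\in P}$ of Borel functions $\mathbb R\to[0,1]$, define
$$\mathcal L(g)=\sum_{p\in P}\sum_i\langle y'(g_pe_i)\Omega_p,\ d(e_i)b\rangle,\qquad
\mathcal R(g)=\sum_{p\in P}\sum_i\langle y'(e_i)\Omega_p,\ d(g_pe_i)b\rangle .$$

**Lemma 4.2.** *Let $\lambda,\gamma\ge0$. Suppose that, for every $g$, both $\mathcal L(g)$ and $\mathcal R(g)$ are within $\gamma$ of $\lambda\sum_{p\in P}m_p\int g_p\,d\nu$. Then*
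$$\lambda\sum_{p\in P}m_p\,\omega_\nu\big((p-q)\delta h,\ h\big)\le2\gamma+C\delta(\|b\|+\lambda).$$

*Proof.* Put
$$Q(j,p,l)=\sum_i\langle y'(e_{ij})\Omega_p,\ d(e_{il})b\rangle.$$
By (4.3), spectral supports add in both vectors. So $Q$ vanishes outside $\Sigma_q$.

We claim that $\sum|Q|\le C\|b\|$. The $i$-th summand of $Q(j,p,l)$ equals
$$\langle e_{ij}\otimes\Omega_p,\ \ell_i'^*d(e_{il})b\rangle+\langle\ell_i'^*\Omega_p,\ Se_{ij}\otimes d(e_{il})b\rangle .$$
By (4.12), the absolute values of the second terms sum over $\Sigma_q$ to at most $C\|b\|/n$. The vectors $e_{ij}\otimes\Omega_p$ are orthogonal. So, for fixed $l$, the absolute values of the first terms sum to at most
$$C\|e_{il}\|\,\|b\|\Big(\sum_{j,p:\ (j,p,l)\in\Sigma_q}\|e_{ij}\|^2m_p\Big)^{1/2}.$$
Cauchy–Schwarz in $l$ again gives $C\|b\|/n$. Summing over $i$ proves the claim.

Let $\chi_p:\mathbb R\to[0,1]$ be $h^{-1}$-Lipschitz. Define step functions by
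$$g_p=\chi_p\big((j+p-q)\delta h\big)\ \text{ on }I_j,\qquad \tilde g_p=\chi_p(l\delta h)\ \text{ on }I_l .$$
These two values differ by at most $3\delta$ when $(j,p,l)\in\Sigma_q$. Therefore
$$|\mathcal L(g)-\mathcal R(\tilde g)|\le3\delta\sum|Q|\le C\delta\|b\|.$$
Moreover, $g_p$ and $\tilde g_p$ are uniformly within $\delta$ of $\chi_p(\cdot+(p-q)\delta h)$ and $\chi_p$, respectively. The hypothesis now gives
$$\lambda\sum_{p\in P}m_p\int\big(\chi_p(z+(p-q)\delta h)-\chi_p(z)\big)\,d\nu(z)\le2\gamma+C\delta(\|b\|+\lambda).$$
Optimize each $\chi_p$ separately, replacing it by $1-\chi_p$ when needed. ∎

### 4.5. The limit measure is a point mass

**Lemma 4.3.** $\bar m=(1-\varepsilon)\delta_0$.

*Proof.* Take $\delta$ such that no point $(j+\frac12)\delta$ is an atom of $\bar m$. This excludes only countably many values.

For fixed $p$, we can then make $\limsup_k\|\Omega_p-f(A/h)\Omega\|$ arbitrarily small with $f\in C_c^\infty(\mathbb R)$. The vector $f(A/h)\Omega$ is an integral of the vectors $W_t\Omega$ against a measure whose total variation does not depend on $k$. Hence (4.11) holds with $\Omega_p$ in place of $W_t\Omega$.

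Fix $R\ge1$, let $P=\{p:|p|\le R/\delta\}$, and take $b=\Omega_q$ with $q\in P$. Up to $o(1)$, we may replace $d(e_i)$ by $d'(e_i)$ in $\mathcal L(g)$, and $y'(e_i)$ by $y(e_i)$ in $\mathcal R(g)$. By (4.9) and its primed version, Lemma 4.2 applies with $\lambda=m_q$ and $\gamma=o(1)$. Summing over $q$ and using (4.4), we obtain
$$c\sum_{p,q\in P}m_pm_q\min(1,\delta|p-q|)\le o(1)+C\delta\sum_{q\in P}\sqrt{m_q}\le o(1)+C\sqrt{R\delta}.$$
Let $k\to\infty$, then $\delta\to0$, then $R\to\infty$. This gives
$$\iint\min(1,|u-u'|)\,d\bar m(u)\,d\bar m(u')=0.$$
So $\bar m$ is a multiple of a point mass, and (4.5) identifies it. ∎

### 4.6. The remaining mass

By Lemma 4.3, a mass tending to $\varepsilon$ lies at distances much larger than $h$. It may be spread over arbitrarily many cells, so the preceding argument does not reach it. We treat it by an expansion in $\varepsilon$.

Fix $\delta\in(0,1)$. Let $f$ be the Fejér probability density with $\int e^{itu}f(t)\,dt=\Lambda(u/\delta h)$. Put
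$$x=1-\int w_tf(t)\,dt\in N,\qquad b=\Omega-x\Omega=\Lambda(A/\delta h)\Omega .$$
Then $\|x\|\le2$, and $b$ has spectral support in $[-\delta h,\delta h]$. Lemma 4.3 and (4.6) give
$$\langle x\Omega,\Omega\rangle\to\varepsilon,\quad\|x\Omega\|^2\to\varepsilon,\quad\|x\Omega-\Omega x\|\to0,\quad\int\|W_t\Omega-\Omega\|^2f(t)\,dt\to2\varepsilon. \tag{4.13}$$

Average the creation maps:
$$L_i=\int W_t^*\,\ell_i'\,(V_t\otimes W_t)f(t)\,dt,\qquad R_i=\int W_t^*\,r_i\,(V_t\otimes W_t)f(t)\,dt .$$
For $\eta\in K_i$, write $L(\eta)a=L_i(\eta\otimes a)$ and $R(\eta)a=R_i(\eta\otimes a)$. By (4.3),
$$y'(\eta)=L(\eta)+L(S\eta)^*,\qquad d(\eta)=R(\eta)+R(F\eta)^*. \tag{4.14}$$
By convexity, $\sum_i\|L_i^*a\|^2\le\|a\|^2$, and likewise for $R_i$. Since $\hat f$ is supported in $[-\delta h,\delta h]$, the maps $L_i^*$ and $R_i^*$ enlarge spectral supports by at most $\delta h$. Here supports refer to $W$ on the domain and to $V\otimes W$ on the range.

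**Lemma 4.4.**
$$\sum_i\|L_i^*d(e_i)b-e_i\otimes\Omega\|^2+\sum_i\|R_i^*y'(Se_i)b-Se_i\otimes\Omega\|^2\le C\varepsilon^2+o(1).$$

*Proof.* By (4.7), $d(e_i)\Omega\approx y'(e_i)\Omega$ and $y'(Se_i)\Omega\approx d(Se_i)\Omega$. Together with (4.3) and (4.8), this gives
$$L_i^*d(e_i)\Omega\approx e_i\otimes\Omega,\qquad R_i^*y'(Se_i)\Omega\approx Se_i\otimes\Omega .$$
It remains to bound the contribution of $x\Omega$. All error terms below are uniform in $t$.

For the first sum, $d(e_i)x\Omega=xy(e_i)\Omega\approx xy'(e_i)\Omega'$. By (4.3),
$$W_td(e_i)x\Omega\approx d'(V_te_i)\beta_t'(x)\Omega'+\beta'_t(x)\,y'(V_te_i)\,\Omega'(w_t-1).$$
Apply the primed (4.8) to the first term and the primed (4.10) to the second. The state of $\Omega'$ is $\beta'$-invariant, so (4.13) gives
$$\sum_i\|\ell_i'^*W_td(e_i)x\Omega\|^2\le2\varepsilon^2+2\varepsilon\|W_t\Omega-\Omega\|^2+o(1).$$

For the second sum, $y'(Se_i)x\Omega\approx y(Se_i)\Omega x$ by (4.13) and (4.7). Hence
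$$W_ty'(Se_i)x\Omega\approx y(V_tSe_i)\,\Omega\beta_t(x)+(w_t-1)\,y(V_tSe_i)\,\Omega\beta_t(x).$$
The unprimed (4.8) and (4.10) give
$$\sum_i\|r_i^*W_ty'(Se_i)x\Omega\|^2\le C\varepsilon^2+C\varepsilon\|W_t\Omega-\Omega\|^2+o(1).$$

Integrate both bounds against $f$, and use convexity and (4.13). ∎

*End of the proof of Proposition 4.1.* By Lemma 4.3, there are finite sets $P=P_k\subset\{p:\delta|p|\ge1\}$ with $\sum_{p\in P}m_p\to\varepsilon$. Form $\mathcal L$ and $\mathcal R$ with this $P$, the vector $b$ above, and $q=0$. By (4.14),
$$\mathcal L(g)=\sum_i\Big\langle\sum_{p\in P}g_pe_i\otimes\Omega_p,\ L_i^*d(e_i)b\Big\rangle+\sum_i\sum_{p\in P}\langle L_i^*\Omega_p,\ Sg_pe_i\otimes d(e_i)b\rangle .$$

We have $\sum_i\|\sum_pg_pe_i\otimes\Omega_p\|^2\le\varepsilon+o(1)$. By Lemma 4.4, the first term is within $C\varepsilon^{3/2}+o(1)$ of $\sum_{p\in P}m_p\int g_p\,d\nu$.

In the second term, expand the two occurrences of $e_i$ as $\sum_je_{ij}$ and $\sum_le_{il}$. By spectral supports, only triples $(j,p,l)\in\Sigma_0$ contribute. By (4.12), this term has absolute value at most
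$$\frac Cn\sum_i\Big(\sum_p\|L_i^*\Omega_p\|^2\Big)^{1/2}\le Cn^{-1/2}=o(1).$$

Next, $y'$ and $d$ commute, so $\langle y'(e_i)\Omega_p,d(g_pe_i)b\rangle=\langle d(Fg_pe_i)\Omega_p,y'(Se_i)b\rangle$. Thus
$$\mathcal R(g)=\sum_i\Big\langle\sum_{p\in P}Fg_pe_i\otimes\Omega_p,\ R_i^*y'(Se_i)b\Big\rangle+\sum_i\sum_{p\in P}\langle R_i^*\Omega_p,\ g_pe_i\otimes y'(Se_i)b\rangle .$$
Since $\sum_i\langle Fg_pe_i,Se_i\rangle=\int g_p\,d\nu$, the same two estimates apply, using the second form of (4.12).

So Lemma 4.2 applies with $\lambda=1$ and $\gamma=C\varepsilon^{3/2}+o(1)$. Using (4.4) and letting $k\to\infty$, we get
$$c\,\varepsilon\le C\varepsilon^{3/2}+C\delta .$$
Letting $\delta\to0$ gives $c\le C\sqrt\varepsilon$. Neither $c$ nor $C$ depends on $\varepsilon$, so this is false for small $\varepsilon$. ∎

## 5. Proof of Theorem B

We pass from small angles to the angle $\pi/2$ by Popa's malleability argument. Consider the unitary representation $Y_t=v_t\mathcal F(U_t)$ on $L^2(M)=\mathcal F(H)$.

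**Step 1: $Y$ has an eigenvector.** Suppose not. On the second summand of (4.1), $B_t$ equals $Y_t\otimes\mathcal U_t|_{\mathcal K}\otimes JY_tJ$, which has no eigenvectors. On the first summand, $B_t$ equals $\mathcal F(V_t)$. Hence $\beta$ is ergodic on $N$.

By Proposition 4.1, there is $\tau=\pi/(2n)$, with $n$ a positive integer, such that $m^\tau$ has an atom $u$. Let $z\in N$ be a weak\* cluster point of the means $\frac1R\int_0^Re^{-iut}w_t\,dt$ as $R\to\infty$. Then $z\Omega=1_{\{u\}}(A)\Omega\ne0$ and $w_t\beta_t(z)=e^{iut}z$.

It follows that $z^*z$ is $\beta$-invariant and $zz^*$ is $\beta'$-invariant. Both flows are ergodic, so we may assume that $z$ is unitary. Its equation reads
$$\theta_\tau(v_t)\alpha_t(z)=e^{iut}zv_t.$$
The unitary $\tilde z=\theta_{(n-1)\tau}(z)\cdots\theta_\tau(z)z$ then satisfies $\theta_{\pi/2}(v_t)\alpha_t(\tilde z)=e^{inut}\tilde zv_t$. So $\tilde z\Omega$ is an eigenvector of the representation $W$ for the angle $\pi/2$, namely
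$$W_t=\theta_{\pi/2}(v_t)\,Jv_tJ\,\mathcal U_t.$$

On the other hand,
$$\mathcal H=\mathcal F(0\oplus H)\otimes\mathcal K_1\otimes\mathcal F(H\oplus0),$$
where $\mathcal K_1$ is spanned by the empty word and the words that begin in the first summand and end in the second. In this decomposition, $W_t=Y_t\otimes\mathcal U_t|_{\mathcal K_1}\otimes JY_tJ$, which has no eigenvectors. This is a contradiction.

**Step 2: the conjugating unitary.** Let $Y$ have an eigenvector with eigenvalue $e^{iut}$. Choose $a\in M$ such that $a\Omega_U$ is not orthogonal to it. Taking means of $e^{-iut}v_t\alpha_t(a)$ gives a nonzero $x\in M$ with
$$v_t\alpha_t(x)=e^{iut}x .$$
Then $xx^*\in M^\beta=\mathbb C$, and we normalize so that $xx^*=1$. The projection $p=x^*x$ lies in $M^\alpha$, and
$$\beta_t(xax^*)=x\alpha_t(a)x^*\qquad(a\in M).$$
Since $\beta$ is ergodic on $M$, the projection $p$ is minimal in $M^\alpha$.

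We claim that $U$ is weakly mixing. Otherwise $M^\alpha$ contains a unital diffuse subalgebra, by one of the following two cases.

- If $U$ fixes a nonzero real vector $\xi$, then $s(\xi)\in M^\alpha$ is semicircular.
- If $\xi$ is a unit eigenvector of $D$ with negative eigenvalue, then $s(\xi)=\ell(\xi)+\sqrt\lambda\,\ell(\bar\xi)^*$ with $0<\lambda\le1$. The element $s(\xi)^*s(\xi)\in M^\alpha$ has atomless distribution, by [VDN] for $\lambda=1$ and [Sh97, Theorem 4.8] for $\lambda<1$.

The algebra $M^\alpha$ is finite, since $\varphi_U$ is a trace on it. A finite algebra with a unital diffuse subalgebra has no minimal projection. This proves the claim.

Therefore $M^\alpha=\mathbb C$, so $p=1$ and $x$ is unitary. The map $\operatorname{Ad}x^*\circ\Theta$ is a conjugacy. It preserves the vacuum states, by uniqueness of the invariant normal state. ∎

## 6. Conjugacies are second quantizations

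In this section $U$ and $V$ are arbitrary, and $\Theta:\Gamma_\kappa(V)\to\Gamma_\kappa(U)$ is a conjugacy preserving the vacuum states. Write $y(\eta)=\Theta(s(\eta))$, $\Omega=\Omega_U$ and $\mathcal U_t=\mathcal F(U_t)$. The symbols $r$ and $d$ now refer to the Fock space $\mathcal F(H)$.

Decompose $H=H_a\oplus H_c$ into its almost periodic and weakly mixing parts. Let $\sigma$ be a symmetric measure of maximal spectral type for $\mathcal U$ on $\mathcal F(H)\ominus\mathcal F(H_a)$. It has no atoms, and it is Rajchman if $U$ is mixing.

**Proposition 6.1.** *Let $\eta\in K_b$ have spectral measure $\nu$. Suppose that $Z(\nu,\sigma)$ is null for every translate of $\sigma$. Then*
$$y(\eta)\Omega\in\mathcal F(H_a)\ \oplus\ \big(\mathcal F(H_a)\otimes H_c\otimes\mathcal F(H_a)\big).$$

*Proof.* Transport the left creation operators of $\mathcal F(K)$ by the unitary $a\Omega_V\mapsto\Theta(a)\Omega$. This gives operators $L(\eta)$ on $\mathcal F(H)$ with
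$$y(\eta)=L(\eta)+L(S\eta)^*.$$
The map $\eta\otimes a\mapsto L(\eta)a$ is an isometry intertwining $V\otimes\mathcal U$ with $\mathcal U$.

Fix $\xi\in H_c\cap H_b$ and $a\in\mathcal F(H)\ominus\mathcal F(H_a)$. Fix also $\Omega_0\in\mathcal F(H_a)$ with $\mathcal U_t\Omega_0=e^{i\lambda t}\Omega_0$. We have $r(\xi)=d(\xi)-r(F\xi)^*$, and $d(\xi)^*=d(F\xi)$ commutes with $y(\eta)$. Hence
$$\begin{aligned}\langle y(\eta)\Omega_0,\ a\otimes\xi\rangle={}&\langle L(\eta)(\Omega_0\otimes F\xi),\ a\rangle-\langle (y(\eta)\Omega_0)\otimes F\xi,\ a\rangle\\&+\langle\Omega_0\otimes F\xi,\ L(S\eta)a\rangle.\end{aligned}\tag{6.1}$$

Replace $\xi$ by $U_{t_1}\xi$ and $a$ by $\mathcal U_{t_2}a$. Each term then has the form $\int e^{-it_1u_1-it_2u_2}\,d\rho(u_1,u_2)$ for a complex measure $\rho$ on $\mathbb R^2$, as follows.

- For the left side, the spectral theorem gives $\rho\ll\sigma\times\sigma$.
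- Each of the first two terms on the right is $e^{-i\lambda t_2}$ times a bounded linear functional evaluated at $V_{-t_2}\eta\otimes U_{t_1-t_2}F\xi$. Its measure is absolutely continuous with respect to the image $\rho_1$ of $\nu\times\sigma$ under $(z,u)\mapsto(u,z+\lambda-u)$.
- The last term is $e^{-i\lambda t_1}$ times a bounded antilinear functional evaluated at $V_{-t_1}S\eta\otimes\mathcal U_{t_2-t_1}a$. Its measure is absolutely continuous with respect to the image $\rho_2$ of $\nu\times\sigma$ under $(z,u)\mapsto(z+\lambda-u,u)$.

Now
$$\rho_1=\int\delta_u\times(\delta_{\lambda-u}*\nu)\,d\sigma(u).$$
By hypothesis, $\delta_{\lambda-u}*\nu\perp\sigma$ for $\sigma$-almost every $u$. A nonzero common minorant of $\rho_1$ and $\sigma\times\sigma$ would disintegrate into common minorants of these fibres. Hence $\rho_1\perp\sigma\times\sigma$. The measure $\rho_2$ is the flip of $\rho_1$, so also $\rho_2\perp\sigma\times\sigma$.

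By uniqueness of Fourier transforms, the left side of (6.1) vanishes. By linearity and density, it vanishes for every $\Omega_0\in\mathcal F(H_a)$.

Finally, let $Q$ be a polynomial in the operators $d(\zeta)$ with $\zeta\in H_a\cap H_b$. Since $\xi\perp H_a$, we have $Q(a\otimes\xi)=a\otimes\xi\otimes Q\Omega$. Therefore
$$\langle y(\eta)\Omega,\ a\otimes\xi\otimes Q\Omega\rangle=\langle y(\eta)Q^*\Omega,\ a\otimes\xi\rangle=0 .$$
The closed span of these test vectors contains every word with at least two letters from $H_c$. ∎

**Proof of Theorem C.** In both cases $\Theta$ is a conjugacy preserving the vacuum states, so $\mathcal F(U)\cong\mathcal F(V)$. Hence $U$ is weakly mixing, and it is mixing if $V$ is.

(1) By (S) and Lemma 3.2, Proposition 6.1 applies to every $\eta\in K_b$. Since $H_a=0$ and $y(\eta)\Omega\perp\Omega$, we get $O\eta:=y(\eta)\Omega\in H$.

The map $O$ extends to an isometric intertwiner $K\to H$. We have $y(\eta)=s(O\eta)$ because $\Omega$ is separating. Taking adjoints gives $OS=SO$, so $O$ commutes with complex conjugation. The range of $\Theta$ maps $\Omega$ into $\mathcal F(OK)$, so $O$ is onto. Thus $\Theta=\Gamma(O)$.

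(2) By Lemma 3.2(2), the same argument applies to every $\eta\in K_b$ with singular spectral measure. It gives a real isometric intertwiner from the singular part of $V$ into that of $U$. The same construction for $\Theta^{-1}$ gives its inverse. ∎

**Proof of Theorem A.** Theorems B and C show that every isomorphism in (1), and every cocycle conjugacy in (2), is of the form $\operatorname{Ad}x\circ\Gamma(O)$. So each of (1) and (2) implies (3). The converse implications are clear.

Take $U=V$. The homomorphism $O\mapsto[\Gamma(O)]$ into $\operatorname{Out}(\Gamma_1(V))$ is then onto. If $\Gamma(O)=\operatorname{Ad}x$, then $x$ lies in the centralizer of $\varphi_V$, which is $\mathbb C$. So $O=1$, and the homomorphism is injective. ∎

**Proof of Corollary D.** We use two results of [HSV], both valid when $\Lambda_V\ne\{0\}$.

- [HSV, Theorem 4.1]: $\Gamma_1(V)$ is isomorphic to the free Araki–Woods factor with spectral measure $\mu_V*\delta_{\Lambda_V}$ and infinite multiplicity.
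- [HSV, Theorem A]: if $\Gamma_1(U)\cong\Gamma_1(V)$, then some isomorphism preserves the free quasi-free states.

The first result gives the "if" direction.

Conversely, take a state-preserving isomorphism $\Theta:\Gamma_1(V)\to\Gamma_1(U)$. Comparing the eigenvalues of $\mathcal F(U)$ and $\mathcal F(V)$ gives $\Lambda_U=\Lambda_V$. Put $\mu=\mu_{V,c}*\delta_{\Lambda_V}$. Let $H_1\subset H_c$ consist of the vectors whose spectral measure is absolutely continuous with respect to $\mu$.

If $\eta\in K_b$ is almost periodic, then $y(\eta)\Omega\in\mathcal F(H_a)$. If $\eta\in K_b$ lies in the weakly mixing part, then Proposition 6.1 applies by Lemma 3.2(1). The spectral measure of $y(\eta)\Omega$ is absolutely continuous with respect to $\mu$, and the class of $\mu$ is $\Lambda_V$-invariant. It follows that
$$y(\eta)\Omega\in\mathcal F(H_a)\otimes H_1\otimes\mathcal F(H_a).$$

Thus every $y(\eta)$ lies in the subalgebra associated with $H_a\oplus H_1$. Since $\Theta$ is onto, $H_1=H_c$. This means that $\mu_{U,c}\ll\mu$. By Lemma 3.2(1), $\mu_{U,c}$ is also translation-singular, so we may exchange $U$ and $V$ to obtain the reverse relation. ∎

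## References

- [Co] A. Connes, *Une classification des facteurs de type III*, Ann. Sci. École Norm. Sup. 6 (1973), 133–252.
- [FS] C. Foiaş, Ş. Strătilă, *Ensembles de Kronecker dans la théorie ergodique*, C. R. Acad. Sci. Paris 267 (1968).
- [Haa] U. Haagerup, *The standard form of von Neumann algebras*, Math. Scand. 37 (1975).
- [Ha] B. Hayes, *1-bounded entropy and regularity problems in von Neumann algebras*, Int. Math. Res. Not. (2018).
- [HMP] B. Host, J.-F. Méla, F. Parreau, *Non singular transformations and spectral analysis of measures*, Bull. Soc. Math. France 119 (1991), 33–90.
- [Ho] C. Houdayer, *Structural results for free Araki–Woods factors and their continuous cores*, J. Inst. Math. Jussieu 9 (2010).
- [HR] C. Houdayer, É. Ricard, *Approximation properties and absence of Cartan subalgebra for free Araki–Woods factors*, Adv. Math. 228 (2011).
- [HSV] C. Houdayer, D. Shlyakhtenko, S. Vaes, *Classification of a family of non-almost-periodic free Araki–Woods factors*, J. Eur. Math. Soc. 21 (2019), 3113–3142.
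- [Is] Y. Isono, *A boundary approach to rigidity of $q$-Araki–Woods factors*, arXiv:2610.27520.
- [KS] J. Keneda, D. Shlyakhtenko, *Cocycle conjugacy of free Bogoljubov actions of $\mathbb R$*, arXiv:2006.00351.
- [OAI] OpenAI, *An isomorphism of the free group factors*, preprint, 2026.
- [Po] S. Popa, *Some rigidity results for non-commutative Bernoulli shifts*, J. Funct. Anal. 230 (2006).
- [Sa] R. Salem, *Sets of uniqueness and sets of multiplicity*, Trans. Amer. Math. Soc. 54 (1943).
- [STV] R. Sasyk, A. Törnquist, S. Vaes, *Non-classification of free Araki–Woods factors and $\tau$-invariants*, Groups Geom. Dyn. 13 (2019), 1219–1234.
- [Sh97] D. Shlyakhtenko, *Free quasi-free states*, Pacific J. Math. 177 (1997).
- [Sh04] D. Shlyakhtenko, *On the classification of full factors of type III*, Trans. Amer. Math. Soc. 356 (2004), 4143–4159.
- [VDN] D. Voiculescu, K. Dykema, A. Nica, *Free Random Variables*, Amer. Math. Soc., 1992.
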